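\documentclass[a4paper,11pt]{amsart}
\usepackage[utf8]{inputenc}
\usepackage[T1]{fontenc}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=3cm]{geometry}
\usepackage{hyperref}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{define}[theorem]{Definition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{prop}[theorem]{Proposition}
\theoremstyle{definition}
\newtheorem{remark}[theorem]{Remark}

\newcommand{\R}{\mathbb{R}}
\newcommand{\PP}{\mathbb{P}}
\newcommand{\DF}{\mathcal{F}}
\newcommand{\CV}{\mathcal{CV}}
\newcommand{\bCV}{\overline{\mathcal{CV}}}
\newcommand{\bL}{\mathbf{L}}
\newcommand{\bM}{\mathbf{M}}
\newcommand{\ext}{\mathrm{ext}}
\newcommand{\Lip}{\mathrm{Lip}}
\newcommand{\eps}{\varepsilon}

\title[Universality of the anticanonical class]{Extremal metrics on toric Fano manifolds: universality of the anticanonical class}
\author{Claude}
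\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We show that the existence problem for extremal Kähler metrics on polarized toric manifolds reduces to the same problem for the anticanonical class of toric Fano manifolds. To any polarized toric manifold we attach an explicit sequence of Fano projective bundles over products of projective spaces. They are eventually extremal if the given manifold is extremal, and eventually relatively K-unstable if it is not. A similar statement holds for all semisimple principal toric fibrations. We deduce that relative K-stability of toric Fano manifolds cannot be tested on degenerations with a bounded number of components.
\end{abstract}

\maketitle

\section{Introduction}

On a toric manifold, the existence of an extremal Kähler metric in the sense of Calabi \cite{Cal82} is a question of convex geometry. By the work of Donaldson \cite{Don}, Zhou--Zhu \cite{ZZ}, Chen--Li--Sheng \cite{CLS}, Chen--Cheng \cite{CC} and He \cite{He}, it is equivalent to the uniform positivity of a linear functional on the convex functions of the moment polytope. Jubert \cite{Jub} proved a weighted version of this for semisimple principal toric fibrations. These criteria involve infinitely many test functions, and one would like to know when they can be replaced by something finite.

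The first place to look is the anticanonical class of a Fano manifold, where such a simplification does occur for the other canonical metrics. Li and Xu \cite{LX} showed that K-stability of a Fano manifold can be tested on degenerations with irreducible central fiber. A toric Fano manifold always carries a Kähler--Ricci soliton, and it is Kähler--Einstein exactly when its Futaki invariant vanishes \cite{WZhu}. The existence of a Mabuchi soliton is read off from the values of one affine function at the vertices of the polytope \cite{Yao}.

For extremal metrics on toric Fano manifolds, the known simple tests work in one direction only. Zhou and Zhu \cite{ZZ} proved stability under an upper bound on the extremal affine function. Delcroix and Jubert \cite{DJ} extended this condition to weighted polytopes and fibrations, and their paper is the starting point of the present one; see also \cite{Nak}. Yotsutani and Zhou \cite{YZ} gave a test for instability, using one convex function with two affine pieces. Mabuchi had asked whether all toric Fano manifolds are relatively K-polystable, and Hwang, Sato and Yotsutani \cite{HSY} answered negatively by checking this test by computer on a manifold of dimension ten. The problem of characterizing the extremal ones remains.

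We show that this problem contains the existence problem for \emph{all} polarized toric manifolds. Let $(X,H)$ be such a manifold, of dimension $n$ and Picard number $\rho$. Its moment polytope is, up to scale, an affine slice $\{u_1=\dots=u_\rho=0\}$ of the anticanonical simplex of $\PP^{n+\rho}$. The linear parts of the $u_i$ determine, for $N$ in an arithmetic progression, a Fano $\PP^{n+\rho}$-bundle over $(\PP^N)^{2\rho}$. Moving the slice by an explicit amount of order $1/q$, and taking an explicit value $N=N_q$, we get a sequence $(Y_q)$. The construction is given in Sections~\ref{sec-construction} and~\ref{sec-polarized}. It uses only linear algebra on the equations of the polytope and the position of its barycenter.

\begin{theorem}\label{thm-main}
Let $(X,H)$ be a polarized toric manifold of dimension $n$ and Picard number $\rho$. Each $Y_q$ is a toric Fano manifold, the projectivization of a sum of $n+\rho+1$ line bundles over $(\PP^{N_q})^{2\rho}$, and the following holds.
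\begin{enumerate}
\item If $c_1(H)$ contains an extremal Kähler metric, then so does $c_1(Y_q)$ for all large $q$.
\item Otherwise, for all large $q$, $(Y_q,-K_{Y_q})$ is relatively K-unstable and $c_1(Y_q)$ contains no extremal Kähler metric.
\end{enumerate}
\end{theorem}

The second case includes the manifolds which are relatively K-semistable but not extremal. If the dimension of the fiber is allowed to grow, the same class of Fano manifolds captures every weighted stability problem considered in \cite{DJ}; this is Theorem~\ref{thm-weights}. In particular it captures manifolds which are far from toric, such as toric fibrations over a base of general type.

\begin{theorem}\label{thm-fibrations}
Let $\alpha$ be a compatible Kähler class on a semisimple principal toric fibration, and let $Y_{\eps,i,N}$ be the toric Fano manifolds built from its weighted polytope in Section~\ref{sec-weights}. Take $\eps$ small enough, then $i$ large enough, then $N$ large enough. If $\alpha$ contains an extremal Kähler metric, then so does $c_1(Y_{\eps,i,N})$. Otherwise $Y_{\eps,i,N}$ is relatively K-unstable for its anticanonical polarization.
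\end{theorem}

Phenomena that are easy to produce with arbitrary weights can therefore be transferred to smooth Fano manifolds. Our main application is that the theorem of Li and Xu has no analogue for extremal metrics, even if one allows any fixed number of components.

\begin{theorem}\label{thm-pieces}
For every integer $m$ there is a toric Fano manifold $Y$, which is a projective bundle over a product of projective spaces, such that:
\begin{enumerate}
\item every non-product toric test configuration of $(Y,-K_Y)$ whose central fiber has at most $m$ irreducible components has positive relative Donaldson--Futaki invariant;
\item $(Y,-K_Y)$ is relatively K-unstable, so that $c_1(Y)$ contains no extremal Kähler metric.
\end{enumerate}
\end{theorem}

By contrast, two components suffice for toric surfaces whose extremal affine function is nonnegative \cite{Don,WZhou}. Theorem~\ref{thm-pieces} also answers Mabuchi's question without computer calculation.

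Near the anticanonical class of a Fano semisimple principal toric fibration, the Futaki invariant is the only obstruction to the existence of a constant scalar curvature Kähler (cscK) metric \cite[Section~4.3]{DJ}. Our method shows that this does not extend to the whole Kähler cone.

\begin{prop}\label{prop-KE}
There is a Kähler--Einstein toric Fano manifold, which is a bundle of products of projective lines over a product of projective spaces, with an ample line bundle whose Futaki invariant vanishes and which is K-unstable.
\end{prop}

The mechanism behind these results is concentration of measure. When $N$ is large, the Duistermaat--Heckman measure on the polytope of the fiber is close to a Gaussian of width $N^{-1/2}$ around the chosen slice. At this scale the scalar curvature of the base contributes, up to an affine function, a positive quadratic potential. This potential stabilizes the normal directions and controls the region away from the slice, so that only the stability of the slice is left.

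Several ingredients are borrowed. The description of a labelled polytope as a slice underlies the Delzant and Lerman--Tolman constructions \cite{LT}. Our compactness argument follows the pattern of \cite[Section~5]{Don} and \cite[Section~2.2]{DJ}. Projective spaces of large dimension were used by Apostolov, Lahdili and Legendre \cite{ALL} to approximate the exponential weight of a Kähler--Ricci soliton.

The existence statements are proved by compactness, and we do not estimate how large the parameters must be. In particular we say nothing about the smallest dimension of a toric Fano manifold without extremal metric. Nor do we decide whether relative K-polystability implies existence on toric Fano manifolds, an implication which fails for general polarized manifolds \cite{Liu}.

Section~\ref{sec-polytopes} contains the convex geometry, and its main result is Theorem~\ref{thm-concentration}. Section~\ref{sec-geometric} recalls the link with extremal metrics and constructs the Fano manifolds. Theorems~\ref{thm-main} and~\ref{thm-fibrations} are proved in Section~\ref{sec-applications}. The examples, including Theorem~\ref{thm-pieces} and Proposition~\ref{prop-KE}, are in Section~\ref{sec-examples}.

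\section{Weighted K-stability of labelled polytopes: concentration on a slice}\label{sec-polytopes}

\subsection{Labelled polytopes and weighted bodies}

A \emph{labelled polytope} $(P,\bL)$ is a compact polytope $P=\{L_1\geq0,\dots,L_d\geq0\}\subset\R^n$ with nonempty interior, given with one affine function $L_j$ for each facet $F_j$. It is \emph{rational} if the $L_j$ have rational coefficients. We do not assume that $P$ is simple. The labelled boundary measure $\sigma$ is defined on $F_j$ by $dL_j\wedge d\sigma=-dx$, so it is the Euclidean measure divided by $|dL_j|$. For continuous weights $v>0$ and $w$, the weighted Donaldson--Futaki invariant is
\begin{equation}\label{eq-DF}
\DF(f)=2\int_{\partial P}fv\,d\sigma-\int_Pfw\,dx .
\end{equation}
When $v=1$, there is a unique affine function $w=l_P$ for which $\DF$ vanishes on affine functions. It is the \emph{extremal affine function}, and we write $\DF_P$ for the corresponding functional. These are the weights we use when none are mentioned.

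We need a slightly larger class of objects. Let $K\subset\R^n$ be a convex body with $0$ in its interior. Its \emph{cone measure} $\kappa$ is the measure on $\partial K$ such that
\begin{equation}\label{eq-cone}
\int_Kf\,dx=\int_{\partial K}\int_0^1f(sy)s^{n-1}\,ds\,d\kappa(y).
\end{equation}
For a labelled polytope, $\kappa=L_j(0)\sigma$ on $F_j$.

\begin{define}
A \emph{weighted body} is a triple $(K,\mu,w)$, where $\mu$ is a finite measure on $\partial K$ with $\mu\geq c\kappa$ for some $c>0$, $w$ is a bounded measurable function on $K$, and the functional
\[ \DF(f)=\int_{\partial K}f\,d\mu-\int_Kfw\,dx \]
vanishes on affine functions.
\end{define}

Let $\CV_\infty(K)$ be the set of continuous convex functions on $K$. For a positive integer $m$, let $\CV_m(K)$ be the set of maxima of at most $m$ affine functions. A convex function is \emph{normalized} if $f\geq f(0)=0$. Any element of $\CV_m(K)$, $m\leq\infty$, becomes a normalized element of $\CV_m(K)$ after subtracting an affine function.

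\begin{define}
A weighted body, or its functional, is
\begin{enumerate}
\item \emph{uniformly K-stable}, or \emph{$\infty$-stable}, if there is $\lambda>0$ such that $\DF(f)\geq\lambda\int_Kf\,dx$ for all normalized $f\in\CV_\infty(K)$;
\item \emph{$m$-stable}, for $m<\infty$, if $\DF(f)>0$ for all non-affine $f\in\CV_m(K)$;
\item \emph{K-unstable} if $\DF(f)<0$ for some $f\in\CV_\infty(K)$.
\end{enumerate}
\end{define}

For the functional \eqref{eq-DF}, the first notion is $(v,w)$-uniform K-stability, and it does not depend on the interior point chosen as origin \cite[Section~2.1]{DJ}. In the third notion, by uniform approximation, $f$ can be taken to be a maximum of finitely many rational affine functions.

We will often use that the value of a convex function at the center of a ball is at most its mean on the ball. We also need the following inequalities.

\begin{lemma}\label{lem-elementary}
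Let $f\in\CV_\infty(K)$ be nonnegative and let $0<r<1$.
\begin{enumerate}
\item $\int_{K\setminus rK}f\,dx\leq(1-r)\int_{\partial K}(f+f(0))\,d\kappa$.
\item If $f(0)=0$, then $(n+1)\int_Kf\,dx\leq\int_{\partial K}f\,d\kappa$.
\item $\int_Kf\,dx\leq\operatorname{diam}(K)\int_{\partial K}f\,d\mathcal H^{n-1}$.
\end{enumerate}
\end{lemma}

\begin{proof}
For the first two, insert $f(sy)\leq sf(y)+(1-s)f(0)$ in \eqref{eq-cone}. For the third, bound $f$ on each chord of a fixed direction by the sum of its values at the two ends, and recall that orthogonal projection does not increase area.
\end{proof}

\subsection{Openness of stability}

Limits of test functions may be infinite on the boundary. If $K$ is a closed convex set with nonempty interior, let $\bCV_\infty(K)$ be the set of lower semicontinuous convex functions $K\to\R\cup\{+\infty\}$ which are finite in the interior. Every convex function on the interior has a unique extension in this set, and its boundary values are the limits along segments starting at any interior point \cite[Theorem~7.5]{Roc}. For $m<\infty$ we put $\bCV_m=\CV_m$.

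In the next statement the limit domain may be unbounded, and the measures need not be supported on the boundary.

\begin{prop}\label{prop-open}
Let $m\leq\infty$ and let $\Omega$ be an open convex subset of a Euclidean space, containing $0$. Let $K_q$ be convex bodies such that each compact subset of $\Omega$ lies in $K_q$ for large $q$. Consider
\[ \DF_q(f)=\int_{K_q}f\,d\mu_q-\int_{K_q}fw_q\,dz,\qquad \DF(g)=\int_{\overline\Omega}g\,d\mu-\int_\Omega gw\,dz, \]
where $\mu_q$, $\mu$ are positive Radon measures and each $w_q$ is bounded. Assume that:
\begin{itemize}
\item[(a)] $w_q\to w$ in $L^1_{\mathrm{loc}}(\Omega)$, and $\int\varphi\,d\mu_q\to\int\varphi\,d\mu$ for every compactly supported Lipschitz function $\varphi$ on the ambient space;
\item[(b)] for each compact $S\subset\Omega$ there is $C_S$ such that $\int_Sf\,dz\leq C_S\int f\,d\mu_q$ for all large $q$ and all normalized $f\in\CV_\infty(K_q)$;
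\item[(c)] for each $\eta>0$ there is a compact $S\subset\Omega$ such that $\int_{K_q\setminus S}f|w_q|\,dz\leq\eta\int f\,d\mu_q$ for all large $q$ and all normalized $f\in\CV_\infty(K_q)$;
\item[(d)] $\DF(g)>0$ for every nonzero normalized $g\in\bCV_m(\overline\Omega)$ which is integrable for $\mu$ and for $|w|\,dz$.
\end{itemize}
Then there is $\lambda>0$ such that $\DF_q(f)\geq\lambda\int f\,d\mu_q$ for all large $q$ and all normalized $f\in\CV_m(K_q)$.
\end{prop}

\begin{proof}
By (b) and (c), for large $q$, a normalized $f$ with $\int f\,d\mu_q=0$ has $\DF_q(f)=0$. So if the conclusion fails, there are, along a subsequence, normalized $f_q\in\CV_m(K_q)$ with
\[ \int f_q\,d\mu_q=1,\qquad\limsup\DF_q(f_q)\leq0 . \]
By (b) the $f_q$ are locally uniformly bounded on $\Omega$. Hence a subsequence converges locally uniformly to a normalized convex function $g$, which we extend to $\overline\Omega$.

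If $m<\infty$, then $g\in\CV_m$. Indeed, write $f_q=\max_{i\leq m}a_{q,i}$ with $a_{q,i}$ affine. We may assume that for each $i$, either $a_{q,i}$ converges, or $\|a_{q,i}\|\to\infty$ and $a_{q,i}/\|a_{q,i}\|$ converges to a nonzero affine function $b_i$. In the second case $b_i\leq0$ on the open set $\Omega$, so $b_i<0$ there and $a_{q,i}\to-\infty$ on $\Omega$. Thus $g$ is the maximum of the limits of the convergent sequences.

By (a) and (c), $g|w|$ is integrable and $\int f_qw_q\,dz\to\int gw\,dz$. Next let $0<r<1$ and $\eta>0$, and let $0\leq\chi\leq1$ be a Lipschitz function with compact support in $r^{-1}\Omega$. Since $f_q(z)\geq f_q(rz)$, for large $q$ we have
\[ f_q(z)\geq\chi(z)\max(g(rz)-\eta,0)\qquad\text{on }K_q . \]
By (a), the $\mu$-integral of the right-hand side is at most $1$. Let $\eta\to0$, then let $\chi$ increase to $1$ on $r^{-1}\Omega\supset\overline\Omega$, then let $r\to1$. Monotone convergence gives $\int g\,d\mu\leq1$, so that
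\[ \DF(g)\leq1-\int gw\,dz=\lim\DF_q(f_q)\leq0 . \]
By (d), $g=0$. But then $\lim\DF_q(f_q)=1$, a contradiction.
\end{proof}

We say that weighted bodies $(K_q,\mu_q,w_q)$ \emph{converge} to a weighted body $(K,\mu,w)$ if the following holds: $K_q\to K$ in the Hausdorff distance; $\mu_q\to\mu$ weakly; $\mu_q\geq c\kappa_q$ with $c>0$ independent of $q$; and the $w_q$ are uniformly bounded and converge to $w$ in $L^1_{\mathrm{loc}}$ of the interior of $K$.

\begin{corollary}\label{cor-open}
Let $m\leq\infty$.
\begin{enumerate}
\item A weighted body is $m$-stable if and only if $\DF(g)>0$ for every non-affine $\mu$-integrable $g\in\bCV_m(K)$.
\item If a sequence of weighted bodies converges to an $m$-stable one, then all but finitely many of its terms are $m$-stable.
\end{enumerate}
\end{corollary}

\begin{proof}
For a convergent sequence, conditions (b) and (c) of Proposition~\ref{prop-open} follow from Lemma~\ref{lem-elementary}(2) and (1). For (c), take $S=rK$ with $r$ close to $1$; it contains $r^2K_q$ for large $q$. By Lemma~\ref{lem-elementary}(2), the conclusion of the proposition implies $m$-stability. Applied to a constant sequence, this proves the ``if'' part of (1).

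The ``only if'' part is clear for $m<\infty$. For $m=\infty$, normalize $g$, apply the definition to $g(r\,\cdot)$ and let $r$ increase to $1$. Finally, (1) gives condition (d) for an $m$-stable limit, which proves (2).
\end{proof}

\subsection{A destabilizing deformation}\label{sec-deformation}

Assume in this subsection that $0$ is the barycenter of $K$. By \eqref{eq-cone}, the functional
\[ \DF_*(f)=2\int_{\partial K}f\,d\kappa-2n\int_Kf\,dx \]
vanishes on affine functions. By Lemma~\ref{lem-elementary}(2), for normalized $f$,
\begin{equation}\label{eq-star}
2\int_Kf\,dx\leq\DF_*(f)\leq2\int_{\partial K}f\,d\kappa .
\end{equation}
For small $\eps>0$, the triple $(K,\mu-2\eps\kappa,w-2n\eps)$ is a weighted body, with functional
\[ \DF^\eps=\DF-\eps\DF_* . \]
If $\DF=\DF_P$, then $\DF^\eps$ is the functional of the labelled polytope $(P,\bL^\eps)$, where
\begin{equation}\label{eq-labels}
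L_j^\eps=\frac{L_j}{1-\eps L_j(0)} .
\end{equation}

\begin{lemma}\label{lem-deformation}
If $\DF$ is uniformly K-stable, then so is $\DF^\eps$ for all small $\eps>0$. If it is not, there is $C$ such that for every small $\eps>0$ there is a convex function $f_\eps$ on $\R^n$ with $f_\eps(0)=0$, with Lipschitz constant at most $C\eps^{-n-1}$, and with $\DF^\eps(f_\eps)\leq-\eps/4$.
\end{lemma}

\begin{proof}
For normalized $f$ we have
\begin{equation}\label{eq-boundary}
c\int_{\partial K}f\,d\kappa\leq\DF(f)+\sup|w|\int_Kf\,dx .
\end{equation}
If $\DF$ is uniformly K-stable, then \eqref{eq-star} and \eqref{eq-boundary} give $\DF_*\leq C\DF$ on normalized functions. The first claim follows.

Otherwise, choose a normalized $f$ with $\int_Kf\,dx=1$ and $\DF(f)\leq\eps/2$. By \eqref{eq-boundary}, $\int f\,d\kappa\leq C$. Put $r=1-a\eps$ and $f_\eps(x)=f(rx)$. Then $0\leq f_\eps\leq f$ on $K$, and Lemma~\ref{lem-elementary}(1) gives
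\[ \int_K(f-f_\eps)\,dx=\int_Kf\,dx-r^{-n}\int_{rK}f\,dx\leq\int_{K\setminus rK}f\,dx\leq Ca\eps . \]
For $a>0$ small and independent of $\eps$, we get $\DF(f_\eps)\leq3\eps/4$ and $\int_Kf_\eps\,dx\geq1/2$. By \eqref{eq-star}, $\DF^\eps(f_\eps)\leq-\eps/4$.

Each point of $\frac{1+r}2K$ is the center of a ball of radius comparable to $\eps$ contained in $K$, so $0\leq f\leq C\eps^{-n}$ on $\frac{1+r}2K$. Hence the subgradients of $f$ at points of $rK$ are bounded by $C\eps^{-n-1}$. We extend $f_\eps$ from $K$ to $\R^n$ as the supremum of the corresponding supporting affine functions.
\end{proof}

\subsection{Concentration on a slice}

Let $(P,\bL)$ be a labelled polytope in $\R^n$ with $d$ facets and with $0$ in its interior. Fix a ball $B$ containing $2P$, and let $\|\varphi\|_{\Lip}$ be the sum of the supremum norm and the Lipschitz constant of $\varphi$ on $B$.

\begin{lemma}\label{lem-continuity}
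All tuples $\bL',\bL''$ close enough to $\bL$ are labellings of polytopes $P',P''\subset B$, and
\[ \Big|\int_{P'}\varphi\,dx-\int_{P''}\varphi\,dx\Big|+\Big|\int_{\partial P'}\varphi\,d\sigma'-\int_{\partial P''}\varphi\,d\sigma''\Big|\leq C\|\bL'-\bL''\|\,\|\varphi\|_{\Lip}, \]
where $C$ depends only on $\bL$ and $B$.
\end{lemma}

\begin{proof}
Suppose that a bounded polyhedron is defined by affine functions which are positive at some point. If these functions change by $O(\eta)$, the new polyhedron lies between the dilates of the old one by factors $1\pm O(\eta)$ about this point. This gives the first estimate.

For the second, write $\{L_j'=0\}$ as a graph over a fixed coordinate hyperplane. The graph map and the density of $\sigma'$ depend smoothly on $\bL'$. So do the $d-1$ affine functions defining the projection of the facet, and they are positive at the projection of a fixed relative interior point of $F_j$. The same argument then applies.
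\end{proof}

Let $k\geq1$ and let $(\Delta,\bM)$ be a labelled polytope in $\R^n\times\R^k$, with coordinates $(x,u)$. We say that $(P,\bL)$ is its \emph{central slice} if $M_j(\cdot,0)=L_j$ for $j\leq d$, and $M_j(\cdot,0)>0$ on $P$ for $j>d$. Suppose that $|u_i|\leq1/2$ on $\Delta$ for all $i$. For $N\geq1$ and $t\in[-\frac12,\frac12]^k$, consider the weights
\begin{equation}\label{eq-weights}
v=\prod_{i=1}^k(1-u_i^2)^N,\qquad w=\Big(l_{\ext}-4N\sum_{i=1}^k\frac{1+t_iu_i}{1-u_i^2}\Big)v,
\end{equation}
where $l_{\ext}$ is the unique affine function of $(x,u)$ for which the functional \eqref{eq-DF} of $\Delta$ vanishes on affine functions.

\begin{theorem}\label{thm-concentration}
Let $(P,\bL)$ be the central slice of $(\Delta,\bM)$. Let $(\Delta_q,\bM_q)$ be labelled polytopes contained in $\R^n\times[-\frac12,\frac12]^k$, with $\bM_q\to\bM$, and let $(P_q,\bL_q)$ be their central slices. Let $N_q\to\infty$ and $t_q\in[-\frac12,\frac12]^k$, and let $\DF_q$ be the functional of $\Delta_q$ for the weights \eqref{eq-weights}.
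\begin{enumerate}
\item If $(P,\bL)$ is $m$-stable, with $m\leq\infty$, then $\DF_q$ is $m$-stable for all large $q$.
\item There is $C$ such that, for all large $q$ and all Lipschitz functions $f$ of $x$ alone,
\[ \big|(N_q/\pi)^{k/2}\DF_q(f)-\DF_{P_q}(f)\big|\leq C\|f\|_{\Lip}N_q^{-1/2}. \]
\end{enumerate}
Here $B$ is taken large enough to contain the projections to $\R^n$ of all the $\Delta_q$.
\end{theorem}

\begin{proof}
We drop the index $q$ from $N$, $t$ and $v$. Constants are independent of $q$, which is always assumed large. Put
\[ \tau=\sqrt{2N}\,u,\qquad\gamma=e^{-|\tau|^2/2},\qquad G=2\sum_i\tau_i^2\,\frac{1+t_iu_i}{1-u_i^2} . \]
Then $w=(A_q-G)v$, where $A_q=l_{\ext}-4N\sum_i(1+t_iu_i)$ is affine. Let $K_q$ be the polytope $\Delta_q$ in the coordinates $(x,\tau)$, and let $\sigma$ be its labelled boundary measure with respect to $dx\,d\tau$. We have
\begin{equation}\label{eq-rescaled}
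(2N)^{k/2}\DF_q(f)=\int f\,d\mu_q-\int_{K_q}fA_qv\,dx\,d\tau,\qquad d\mu_q=2v\,d\sigma+Gv\,dx\,d\tau .
\end{equation}
Since $|u_i|,|t_i|\leq1/2$, the following bounds hold on $K_q$:
\begin{equation}\label{eq-bounds}
0\leq\gamma-v\leq\frac{C|\tau|^4\gamma}{N},\qquad|\tau|^2\leq G\leq4|\tau|^2,\qquad\big|G-2|\tau|^2\big|\leq\frac{C|\tau|^3}{\sqrt N}.
\end{equation}

\emph{Step 1: comparison with a product.} On $P_q\times\R^k$ define
\[ d\bar\mu_q=2\gamma\,d\sigma_{P_q}\,d\tau+2|\tau|^2\gamma\,dx\,d\tau, \]
and define $\mu$ on $P\times\R^k$ in the same way. We claim that if $\varphi$ is continuous and $\|\varphi(\cdot,\tau)\|_{\Lip}\leq1+|\tau|^2$ for all $\tau$, then
\begin{equation}\label{eq-comparison}
\Big|\int\varphi\,d\mu_q-\int\varphi\,d\bar\mu_q\Big|+\Big|\int_{K_q}\varphi v\,dx\,d\tau-\int_{P_q\times\R^k}\varphi\gamma\,dx\,d\tau\Big|\leq\frac C{\sqrt N}.
\end{equation}
There is a fixed $\delta>0$ such that, for $|u|\leq\delta$, the slice $P_{q,\tau}$ of $K_q$ is a polytope labelled by the first $d$ functions $M_{q,j}(\cdot,u)$, and the other labels are positive on it. In this region $d\sigma=d\sigma_{P_{q,\tau}}\,d\tau$. The labels of $P_{q,\tau}$ differ from $\bL_q$ by $O(|\tau|/\sqrt N)$. By Lemma~\ref{lem-continuity} and \eqref{eq-bounds}, the error made on each such slice is at most $N^{-1/2}\gamma$ times a fixed polynomial in $|\tau|$. The region $|u|>\delta$ contributes to each of the four integrals at most a constant times a power of $N$ times $e^{-N\delta^2}$. This proves the claim.

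\emph{Step 2: the extremal function.} The function $A_q$ is determined by the linear system
\[ \int_{K_q}aA_qv\,dx\,d\tau=\int a\,d\mu_q,\qquad a\in\{1,x_1,\dots,x_n,\tau_1,\dots,\tau_k\}. \]
Since $\int\tau_i\gamma\,d\tau=\int\tau_i|\tau|^2\gamma\,d\tau=0$ and $\int|\tau|^2\gamma\,d\tau=k\int\gamma\,d\tau$, the same system for $P_q\times\R^k$, $\gamma$ and $\bar\mu_q$ has the solution $l_{P_q}+2k$. Its matrix converges to an invertible Gram matrix. By \eqref{eq-comparison}, the coefficients of $A_q$ in the variables $(x,\tau)$ therefore satisfy
\begin{equation}\label{eq-extremal}
A_q=l_{P_q}+2k+O(N^{-1/2}).
\end{equation}
For $f=f(x)$, formulas \eqref{eq-rescaled}, \eqref{eq-comparison} and \eqref{eq-extremal} show that, up to $O(\|f\|_{\Lip}N^{-1/2})$, the number $(2N)^{k/2}\DF_q(f)$ equals
\[ \int f\,d\bar\mu_q-\int_{P_q\times\R^k}f\,(l_{P_q}+2k)\gamma\,dx\,d\tau=(2\pi)^{k/2}\DF_{P_q}(f). \]
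This proves (2).

\emph{Step 3: no mass escapes.} We apply Proposition~\ref{prop-open} to \eqref{eq-rescaled}, with $\Omega=\operatorname{int}(P)\times\R^k$, limit measure $\mu$ and limit density $(l_P+2k)\gamma$. Condition (a) follows from Steps 1 and 2 and Lemma~\ref{lem-continuity}.

Let $f\in\CV_\infty(K_q)$ be nonnegative. On $\{|\tau|\geq1\}$ we have $v\leq Gv$, and on $\{|\tau|\leq1\}$ we can apply Lemma~\ref{lem-elementary}(3) to each slice. Hence
\begin{equation}\label{eq-L1}
\int_{K_q}fv\,dx\,d\tau\leq C\int f\,d\mu_q .
\end{equation}
Since $v\to\gamma$ locally uniformly, this gives (b).

For (c), take $S=rP\times\{|\tau|\leq T\}$ with $T\geq1$ and $r<1$. By \eqref{eq-extremal}, $|A_q|\leq C(1+|\tau|)$ on $K_q$. As $G\geq|\tau|^2$, we get
\[ \int_{K_q\cap\{|\tau|>T\}}f|A_q|v\,dx\,d\tau\leq\frac CT\int f\,d\mu_q . \]
For $|\tau|\leq T$ and $q$ large, the slice $P_{q,\tau}$ contains a fixed ball centered at $0$, and $r^2P_{q,\tau}\subset rP$. The first property and Lemma~\ref{lem-elementary}(3) bound $f(0,\tau)$ by a constant times the boundary integral of $f(\cdot,\tau)$. Lemma~\ref{lem-elementary}(1) then gives
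\[ \int_{P_{q,\tau}\setminus rP}f(x,\tau)\,dx\leq C(1-r)\int_{\partial P_{q,\tau}}f(\cdot,\tau)\,d\sigma_{P_{q,\tau}} . \]
Altogether,
\[ \int_{K_q\setminus S}f|A_q|v\,dx\,d\tau\leq C\big(T^{-1}+T(1-r)\big)\int f\,d\mu_q . \]
Choosing first $T$ and then $r$ proves (c).

\emph{Step 4: positivity of the limit.} Let $g\in\bCV_m(P\times\R^k)$ be normalized and $\mu$-integrable, and put $h(\tau)=\int_Pg(x,\tau)\,dx$. The function $h$ is nonnegative and convex, and $\int|\tau|^2h\gamma\,d\tau<\infty$. So $h$ is finite almost everywhere, hence everywhere. The limit functional is
\begin{equation}\label{eq-limit}
\DF(g)=\int_{\R^k}\DF_P\big(g(\cdot,\tau)\big)\gamma\,d\tau+2\int_{\R^k}(|\tau|^2-k)\,h\gamma\,d\tau .
\end{equation}
Each $g(\cdot,\tau)$ lies in $\bCV_m(P)$. By Corollary~\ref{cor-open}(1), the first term is nonnegative. It vanishes only if $g(\cdot,\tau)$ is affine for almost every $\tau$, and then for every $\tau$ by continuity on $\Omega$.

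The second term does not change if we subtract an affine function from $h$ so as to normalize it. Let $\bar h(s)$ be the mean of the normalized function on the sphere of radius $s$. Then $\bar h$ is nondecreasing, $\bar h(0)=0$, and the second term equals
\[ 2\int_{\R^k}(|\tau|^2-k)\big(\bar h(|\tau|)-\bar h(\sqrt k)\big)\gamma\,d\tau\geq0 . \]
It vanishes only if $\bar h=0$, that is, only if $h$ is affine.

Suppose now that $\DF(g)\leq0$. Then $g(\cdot,0)$ is affine and normalized, so it vanishes and $h(0)=0$. Moreover $h$ is affine and nonnegative on $\R^k$. Hence $h=0$ and $g=0$. This proves (d). Statement (1) follows from Proposition~\ref{prop-open} and \eqref{eq-L1}, because $v$ has a positive minimum on each $K_q$.
\end{proof}

\section{Geometric origin of the concentrating weights}\label{sec-geometric}

\subsection{Extremal metrics and test configurations}

The moment polytope of a toric manifold is labelled by affine functions whose differentials are the primitive inward normals. We use the following results.

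\begin{theorem}[\cite{Don,ZZ,CLS,CC,He}, see \cite{Apo}]\label{thm-toric}
A Kähler class on a compact toric manifold contains an extremal Kähler metric if and only if its labelled moment polytope is uniformly K-stable.
\end{theorem}

A semisimple principal toric fibration \cite{ACGT,Jub} is a bundle with toric fiber over a product of cscK Hodge manifolds $(B_a,\omega_a)$, associated with a principal torus bundle of curvature $\sum_a\omega_a\otimes p_a$. A compatible Kähler class is given by a moment polytope $\Delta$ of the fiber and by affine functions $\ell_a=p_a+c_a$ which are positive on $\Delta$. Let $n_a$ and $s_a$ be the dimension and the scalar curvature of $B_a$.

\begin{theorem}[{\cite[Theorem~3]{Jub}}]\label{thm-Jubert}
A compatible class contains an extremal Kähler metric if and only if $\Delta$ is uniformly K-stable for the weights
\begin{equation}\label{eq-fibration}
v=\prod_a\ell_a^{n_a},\qquad w=\Big(l_{\ext}-\sum_a\frac{s_a}{\ell_a}\Big)v,
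\end{equation}
where $l_{\ext}$ is the affine function for which \eqref{eq-DF} vanishes on affine functions.
\end{theorem}

For a polarized toric manifold with polytope $P$, toric test configurations correspond to rational piecewise affine convex functions $f$ on $P$, and product configurations to affine functions. The irreducible components of the central fiber correspond to the maximal domains on which $f$ is affine. The relative Donaldson--Futaki invariant is a positive multiple of $\DF_P(f)$ \cite{Don,ZZ}. Thus, if $P$ is K-unstable, the manifold is relatively K-unstable. If $P$ is $m$-stable, all non-product toric test configurations with at most $m$ components have positive invariant. The Futaki invariant vanishes exactly when $l_P$ is constant.

\subsection{Toric fibrations over products of projective spaces}

Let $\Delta\subset\R^e$ be a Delzant polytope, with coordinate $y$. Let $\ell_1,\dots,\ell_b$ be affine functions with integral linear part which are positive on $\Delta$, and let $N\geq1$. Put
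\begin{equation}\label{eq-total}
\widehat\Delta=\Big\{(y,z^1,\dots,z^b)\in\Delta\times(\R^N)^b\ :\ z^a_s\geq0,\ \ \ell_a(y)-\sum_{s=1}^Nz^a_s\geq0\Big\},
\end{equation}
labelled by the labels of $\Delta$ and the affine functions appearing in \eqref{eq-total}. This polytope is combinatorially the product of $\Delta$ with $b$ simplices. At each vertex the normals form a block triangular matrix with unimodular diagonal blocks, so $\widehat\Delta$ is Delzant. The associated toric manifold is a semisimple principal toric fibration over $(\PP^N)^b$, with $n_a=N$ and $s_a=2N(N+1)$. Let $\DF$ be the functional of $\Delta$ for the corresponding weights \eqref{eq-fibration}.

Since we want to count affine pieces, we compare $\DF$ and $\DF_{\widehat\Delta}$ directly.

\begin{lemma}\label{lem-total}
The extremal affine function of $\widehat\Delta$ is $l_{\ext}(y)$. If $\DF$ is K-unstable, then so is $\widehat\Delta$. If $\DF$ is $m$-stable, with $m\leq\infty$, then so is $\widehat\Delta$.
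\end{lemma}

\begin{proof}
Let $\Sigma\subset\R^N$ be the standard simplex. All its labels equal $1/(N+1)$ at the barycenter, so
\[ \DF_\Sigma(h)=2\int_{\partial\Sigma}h\,d\sigma-2N(N+1)\int_\Sigma h\,d\zeta=(N+1)\DF_*(h). \]
By \eqref{eq-star}, $\Sigma$ is uniformly K-stable.

Identify $\widehat\Delta$ with $\Delta\times\Sigma^b$ through $z^a=\ell_a(y)\zeta^a$. This parametrization is affine in each of the variables $y,\zeta^1,\dots,\zeta^b$ when the others are fixed. Lebesgue measure becomes $v\,dy\,d\zeta$. The boundary measure becomes $v\,d\sigma_\Delta\,d\zeta$ on the facets coming from $\Delta$. It becomes $(v/\ell_a)\,dy\,d\sigma_\Sigma\,d\zeta'$ on those coming from the $a$-th simplex, where $\zeta'$ denotes the other simplex variables. Therefore
\begin{multline}\label{eq-splitting}
2\int_{\partial\widehat\Delta}g\,d\sigma-\int_{\widehat\Delta}g\,l_{\ext}\,dy\,dz
=\int_{\Sigma^b}\DF\big(g(\cdot,\zeta)\big)\,d\zeta\\
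+\sum_{a=1}^b\int_{\Delta\times\Sigma^{b-1}}\frac v{\ell_a}\,\DF_\Sigma\big(\zeta^a\mapsto g(y,\zeta)\big)\,dy\,d\zeta' .
\end{multline}
If $g$ is affine on $\widehat\Delta$, the right-hand side vanishes. This proves the first claim, and shows that the left-hand side is $\DF_{\widehat\Delta}(g)$. If $g$ depends only on $y$, we get $\DF_{\widehat\Delta}(g)=(N!)^{-b}\DF(g)$, which proves the second claim.

Assume that $\DF$ is $m$-stable. Let $g\in\bCV_m(\widehat\Delta)$ be integrable on the boundary and normalized at an interior point. When all variables but one are fixed at interior values, $g$ restricts to an element of $\bCV_m$. By Corollary~\ref{cor-open}(1), all terms on the right of \eqref{eq-splitting} are nonnegative. If they vanish, then $g$ is affine in each of $y,\zeta^1,\dots,\zeta^b$ separately in the interior. A nonnegative affine function vanishing at an interior point is zero. Applying this to one variable after another gives $g=0$. We conclude by Corollary~\ref{cor-open}(1).
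\end{proof}

The weights \eqref{eq-weights} arise as follows. Let $(x,u)$ be rational affine coordinates on $\R^e$ such that $|u_i|\leq1/2$ on $\Delta$ for $1\leq i\leq k$. Let $o\in\Delta$ be a rational point and put $t_i=-u_i(o)$. We take $b=2k$ and
\begin{equation}\label{eq-twists}
\ell_i^+=(N+1)\,\frac{1+u_i}{1-t_i},\qquad\ell_i^-=(N+1)\,\frac{1-u_i}{1+t_i}.
\end{equation}
Let $D$ be the least common denominator of the coefficients of the functions $(1\pm u_i)/(1\mp t_i)$ of $y$. We call $N$ \emph{admissible} if $D$ divides $N+1$. In that case the $\ell_i^\pm$ have integer coefficients. The weight $v$ in \eqref{eq-fibration} is a positive multiple of $\prod_i(1-u_i^2)^N$, and
\[ \frac{2N(N+1)}{\ell_i^+}+\frac{2N(N+1)}{\ell_i^-}=2N\Big(\frac{1-t_i}{1+u_i}+\frac{1+t_i}{1-u_i}\Big)=4N\,\frac{1+t_iu_i}{1-u_i^2}. \]
So $\DF$ is a positive multiple of the functional with weights \eqref{eq-weights}.

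Suppose moreover that all labels of $\Delta$ equal $1$ at $o$. Since $\ell_i^\pm(o)=N+1$, all labels of $\widehat\Delta$ equal $1$ at the point $y=o$, $z^a_s=1$. Then $\widehat\Delta$ is the anticanonical polytope of a toric Fano manifold; compare \cite[Section~5]{AJL}.

\subsection{The Fano manifolds attached to a labelled polytope}\label{sec-construction}

Let $(P,\bL)$ be a rational labelled polytope in $\R^n$ with $d$ facets and with $0$ in its interior, and put $k=d-n$. Order the labels so that $dL_1,\dots,dL_n$ are independent. Multiplying all labels by the same positive rational number only rescales $\DF_P$, so we may assume that $\sum_jL_j<d+1$ on $P$. Let
\[ \Delta=\Big\{y\in\R^d\ :\ y_1\geq0,\ \dots,\ y_d\geq0,\ \ d+1-\sum_jy_j\geq0\Big\} \]
be the anticanonical simplex of $\PP^d$. All its labels equal $1$ at $o=(1,\dots,1)$. Define affine coordinates $(x,u)$ on $\R^d$ by
\begin{equation}\label{eq-coordinates}
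y_j=L_j(x)\quad(1\leq j\leq n),\qquad y_{n+i}=L_{n+i}(x)+Ru_i\quad(1\leq i\leq k),
\end{equation}
where $R$ is an integer so large that $|u_i|<1/2$ on $\Delta$. In these coordinates, $(P,\bL)$ is the central slice of $\Delta$.

\begin{define}
For admissible $N$, we denote by $Y_N(P,\bL)$ the toric Fano manifold whose anticanonical polytope is given by \eqref{eq-total}, \eqref{eq-twists} and \eqref{eq-coordinates}.
\end{define}

It is the projectivization of a sum of $d+1$ line bundles over $(\PP^N)^{2k}$. One of them is trivial, and the multidegrees of the others are, up to the sign convention, the coefficients of $y_1,\dots,y_d$ in the $\ell_i^\pm$ \cite[Section~7.3]{Cox}.

\section{Geometric applications of the concentration theorem}\label{sec-applications}

\subsection{The general statement}

\begin{theorem}\label{thm-general}
Let $(P,\bL)$ be a rational labelled polytope and let $m\leq\infty$. If $(P,\bL)$ is $m$-stable, then so is the anticanonical polytope of $Y_N(P,\bL)$ for all large admissible $N$. If $(P,\bL)$ is K-unstable, then so is this polytope for all large admissible $N$.
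\end{theorem}

\begin{proof}
Apply Theorem~\ref{thm-concentration} with $\Delta_q=\Delta$, and then Lemma~\ref{lem-total}. In the unstable case, use part (2) of Theorem~\ref{thm-concentration} with a fixed piecewise affine convex $f$ such that $\DF_P(f)<0$.
\end{proof}

\subsection{Polarized toric manifolds}\label{sec-polarized}

Theorem~\ref{thm-general} does not decide existence when $(P,\bL)$ is neither uniformly K-stable nor K-unstable. The deformation of Section~\ref{sec-deformation} removes this gap.

Let $(P,\bL)$ be the labelled moment polytope of $(X,H)$, translated so that its barycenter is $0$. It is rational and has $d=n+\rho$ facets. Order and rescale the labels, and choose $R$, as in Section~\ref{sec-construction}. For all large integers $q$, the labelling $\bL^{1/q}$ of \eqref{eq-labels} satisfies the same strict inequalities with the same $R$. Let $D_q$ be the corresponding denominator, and define
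\[ N_q=q^{2n+5}D_q-1,\qquad Y_q=Y_{N_q}(P,\bL^{1/q}). \]

\begin{proof}[Proof of Theorem~\ref{thm-main}]
Let $\Delta_q$ be the simplex $\Delta$, written in the coordinates \eqref{eq-coordinates} attached to $\bL^{1/q}$. Its labels are
\[ L_j^{1/q}(x)\quad(j\leq n),\qquad L_{n+i}^{1/q}(x)+Ru_i,\qquad d+1-\sum_jL_j^{1/q}(x)-R\sum_iu_i . \]
They converge to the labels attached to $\bL$, and the central slice of $\Delta_q$ is $(P,\bL^{1/q})$. So Theorem~\ref{thm-concentration} applies.

If $c_1(H)$ contains an extremal metric, then $(P,\bL)$ is uniformly K-stable by Theorem~\ref{thm-toric}. For large $q$, so is $\DF_q$ by Theorem~\ref{thm-concentration}(1), and so is the polytope of $Y_q$ by Lemma~\ref{lem-total}. Theorem~\ref{thm-toric} provides an extremal metric in $c_1(Y_q)$.

Otherwise $(P,\bL)$ is not uniformly K-stable. Let $f_{1/q}$ be the function given by Lemma~\ref{lem-deformation}. By Theorem~\ref{thm-concentration}(2),
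\[ (N_q/\pi)^{\rho/2}\DF_q(f_{1/q})\leq-\frac1{4q}+Cq^{n+1}N_q^{-1/2}\leq-\frac1{4q}+C'q^{-3/2}. \]
This is negative for large $q$. By Lemma~\ref{lem-total}, $(Y_q,-K_{Y_q})$ is relatively K-unstable, and by Theorem~\ref{thm-toric} there is no extremal metric in $c_1(Y_q)$.
\end{proof}

\subsection{Arbitrary weights}\label{sec-weights}

At the cost of one more dimension, weights can be replaced by labels. Let $(K,\mu,w)$ be a weighted body in $\R^n$ with functional $\DF$, and fix a constant $A>\sup|w|$. On the boundary of the cylinder $\widetilde K=K\times[-1,1]$, with last coordinate $s$, define
\[ \widetilde\mu=\mu\otimes ds\ \text{ on }\partial K\times[-1,1],\qquad\widetilde\mu=(A-w)\,dx\ \text{ on }K\times\{1\}\text{ and on }K\times\{-1\}. \]
The functional $\widetilde\DF(g)=\int g\,d\widetilde\mu-A\int_{\widetilde K}g\,dx\,ds$ can be written
\begin{equation}\label{eq-cylinder}
\widetilde\DF(g)=\int_{-1}^1\DF\big(g(\cdot,s)\big)\,ds+\int_K(A-w)\Big(g(x,1)+g(x,-1)-\int_{-1}^1g(x,s)\,ds\Big)dx .
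\end{equation}
It vanishes on affine functions, so $(\widetilde K,\widetilde\mu,A)$ is a weighted body.

We now discretize it. Choose rational polytopes $Q_i\to\widetilde K$ such that the largest diameter of a facet of $Q_i$ tends to $0$. They exist because $\widetilde K$ is a limit of strictly convex bodies, and polytopes converging to a strictly convex body have this property. Assign to each facet of $Q_i$ the $\widetilde\mu$-mass of the cone that it spans from $0$, sharing equally the mass of points which lie in several cones. Label the facet by a rational affine function so that its measure for $2\sigma_i$ is between $1$ and $1+1/i$ times this mass. If $(K,\mu,w)$ is invariant under $x\mapsto-x$, we choose $Q_i$ and its labelling centrally symmetric.

\begin{prop}\label{prop-labels}
Let $m\leq\infty$. If $(K,\mu,w)$ is $m$-stable, then so is the labelled polytope $Q_i$ for all large $i$. If it is K-unstable, then so is $Q_i$ for all large $i$.
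\end{prop}

\begin{proof}
Since the facets shrink, $2\sigma_i\to\widetilde\mu$ weakly. The cone over a facet cuts out comparable volumes in $Q_i$ and in $\widetilde K$, so $\sigma_i\geq c\kappa_{Q_i}$ with $c>0$ independent of $i$. The linear systems defining $l_{Q_i}$ converge, so $l_{Q_i}\to A$. Thus $(Q_i,2\sigma_i,l_{Q_i})$ converges to $(\widetilde K,\widetilde\mu,A)$. In particular, for a piecewise affine convex function $f$ of $x$ alone, $\DF_{Q_i}(f)\to\widetilde\DF(f)=2\DF(f)$. This proves the second claim.

Assume that $\DF$ is $m$-stable, and let $g\in\bCV_m(\widetilde K)$ be normalized and $\widetilde\mu$-integrable. Both terms in \eqref{eq-cylinder} are nonnegative, the first by Corollary~\ref{cor-open}(1) and the second by convexity in $s$. If both vanish, then in the interior $g$ is affine in $x$ and in $s$ separately. Being normalized, it is zero. By Corollary~\ref{cor-open}, $\widetilde\DF$ is $m$-stable, and so is $Q_i$ for large $i$.
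\end{proof}

Let now $(P,\bL)$ be any labelled polytope, with continuous weights $v>0$ and $w$ such that the functional \eqref{eq-DF} vanishes on affine functions. Put the origin at the barycenter. For small $\eps>0$, let $Q_{\eps,i}$ be the labelled polytopes obtained as above from $\DF^\eps$, and for admissible $N$ set $Y_{\eps,i,N}=Y_N(Q_{\eps,i})$.

\begin{theorem}\label{thm-weights}
Take $\eps$ small enough, then $i$ large enough, then $N$ admissible and large enough. If $(P,\bL)$ is $(v,w)$-uniformly K-stable, then $c_1(Y_{\eps,i,N})$ contains an extremal Kähler metric. Otherwise $Y_{\eps,i,N}$ is relatively K-unstable for its anticanonical polarization.
\end{theorem}

\begin{proof}
By Lemma~\ref{lem-deformation}, $\DF^\eps$ is uniformly K-stable in the first case and K-unstable in the second. Apply Proposition~\ref{prop-labels}, Theorem~\ref{thm-general} and Theorem~\ref{thm-toric}.
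\end{proof}

Theorem~\ref{thm-fibrations} follows from Theorem~\ref{thm-weights}, applied to the weights \eqref{eq-fibration}, and from Theorem~\ref{thm-Jubert}.

\section{Examples}\label{sec-examples}

\subsection{A disc with a circular crease}

We begin with a functional which is positive on all non-affine piecewise affine convex functions, but vanishes on a convex function creased along a circle. Let $K\subset\R^2$ be the unit disc, with polar coordinates $(r,\theta)$, and put
\[ \psi=\big(\tfrac14-r^2\big)^2,\qquad\phi(r)=\big(r-\tfrac12\big)^2(1-r). \]
Let $\mu=\frac14d\theta$ on the unit circle. Let $w=-\nabla^2\psi$ for $r<\frac12$, where $\nabla^2$ is the Euclidean Laplacian, and $w=-\phi''(r)/r$ for $r>\frac12$. Both $\psi$ and $\phi$ vanish to second order at $r=\frac12$, while $\phi(1)=0$ and $\phi'(1)=-\frac14$. Integrating by parts in the two regions separately gives
\begin{equation}\label{eq-disc}
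\DF(f)=\int_{\{r<1/2\}}\psi\,\nabla^2f\,dx+\int_0^{2\pi}\!\!\int_{1/2}^1\phi\,\partial_r^2f\,dr\,d\theta .
\end{equation}
This holds for all convex functions on $\R^2$, the second derivatives being positive measures. In particular $(K,\mu,w)$ is a weighted body.

\begin{lemma}\label{lem-disc}
This weighted body is $m$-stable for every finite $m$, and $\DF(f_0)=0$ for $f_0=\max(r-\frac12,0)$.
\end{lemma}

\begin{proof}
The second claim is clear from \eqref{eq-disc}. Let $f$ be a maximum of finitely many affine functions. Then $\DF(f)\geq0$, and we suppose that equality holds. The function $f$ is harmonic in $\{r<\frac12\}$, hence affine there. Subtracting this affine function, we may assume that $f\geq0$ and that $f=0$ on $\{r\leq\frac12\}$.

The zero set of $f$ is a polyhedron containing this closed disc, so its boundary meets the circle $r=\frac12$ in finitely many points. Thus on all but finitely many rays, $f$ vanishes for $r$ slightly larger than $\frac12$. By \eqref{eq-disc}, on almost every ray $f$ is affine in $r\in(\frac12,1)$. Hence $f=0$ on $K$.
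\end{proof}

\begin{corollary}\label{cor-polytope}
For every finite $m$ there is a centrally symmetric rational labelled polytope in $\R^3$, with more than six facets, which is $m$-stable and K-unstable.
\end{corollary}

\begin{proof}
By Corollary~\ref{cor-open}(2), the deformation $\DF^\eps$ of the disc is $m$-stable for small $\eps>0$. It is K-unstable, since $\DF^\eps(f_0)=-\eps\DF_*(f_0)<0$ by \eqref{eq-star}. Apply Proposition~\ref{prop-labels} to it and take $Q_i$ with $i$ large.
\end{proof}

\subsection{Degenerations with many components}

\begin{proof}[Proof of Theorem~\ref{thm-pieces}]
Let $(P,\bL)$ be given by Corollary~\ref{cor-polytope}. By Theorem~\ref{thm-general}, for large admissible $N$, the anticanonical polytope of $Y=Y_N(P,\bL)$ is both $m$-stable and K-unstable. These two properties give (1) and (2).
\end{proof}

\begin{remark}
For these manifolds, Székelyhidi's optimal destabilizing function \cite{Sze,LSY} is not a maximum of $m$ affine functions, since it destabilizes. The optimal destabilizer for Ding stability of a toric Fano variety, on the other hand, has at most two affine pieces \cite{Yao}.
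\end{remark}

\subsection{A Kähler--Einstein example}

\begin{proof}[Proof of Proposition~\ref{prop-KE}]
Let $(P,\bL)$ be given by Corollary~\ref{cor-polytope}. Its labels come in pairs $c_j\pm\lambda_j$, $1\leq j\leq e$, where $e>3$, the $c_j$ are positive rational numbers and the $\lambda_j$ are rational linear forms. We may assume that $\lambda_1,\lambda_2,\lambda_3$ are independent. Consider the two moment polytopes
\[ \Delta=\prod_{j=1}^e[-c_j,c_j],\qquad\Delta_0=[-1,1]^e \]
of $(\PP^1)^e$. Define linear coordinates $(x,u)$ on $\R^e$ by $y_j=\lambda_j(x)$ for $j\leq3$ and $y_{3+i}=\lambda_{3+i}(x)+Ru_i$, where the integer $R$ is so large that $|u_i|\leq1/2$ on both polytopes. Then $(P,\bL)$ is the central slice of $\Delta$.

Take $o=0$ in \eqref{eq-twists}, so that $\ell_i^\pm=(N+1)(1\pm u_i)$. For admissible $N$, the polytopes $\widehat\Delta$ and $\widehat\Delta_0$ have the same normal fan, and define one toric manifold $Y$. It is a $(\PP^1)^e$-bundle over $(\PP^N)^{2(e-3)}$. It is Fano, with anticanonical polytope $\widehat\Delta_0$, and a multiple of $\widehat\Delta$ defines an ample line bundle $H$ on it.

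Since $t=0$, the data defining $l_{\ext}$ in \eqref{eq-weights} are invariant under $y\mapsto-y$, both for $\Delta$ and for $\Delta_0$. So $l_{\ext}$ is constant in both cases. By Lemma~\ref{lem-total}, the Futaki invariants of $c_1(Y)$ and $c_1(H)$ vanish, and $Y$ is Kähler--Einstein by \cite{WZhu}. Finally, for large $N$, Theorem~\ref{thm-concentration}(2) and Lemma~\ref{lem-total} show that $\widehat\Delta$ is K-unstable.
\end{proof}

\subsection{Comments on the Picard number}

The Picard number of $Y_N(P,\bL)$ is $2(d-n)+1$, independently of $N$. Legendre \cite{Leg} found K-unstable rational labelled quadrilaterals. By Theorem~\ref{thm-general}, each of them yields infinitely many Fano $\PP^4$-bundles over $(\PP^N)^4$ with no extremal metric in the anticanonical class. These have Picard number five.

\begin{thebibliography}{99}

\bibitem{Apo} V. Apostolov, \textit{The Kähler geometry of toric manifolds}, lecture notes, arXiv:2208.12493.

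\bibitem{ACGT} V. Apostolov, D. M. J. Calderbank, P. Gauduchon and C. Tønnesen-Friedman, \textit{Extremal Kähler metrics on projective bundles over a curve}, Adv. Math. \textbf{227} (2011), 2385--2424.

\bibitem{AJL} V. Apostolov, S. Jubert and A. Lahdili, \textit{Weighted K-stability and coercivity with applications to extremal Kähler and Sasaki metrics}, arXiv:2104.09709.

\bibitem{ALL} V. Apostolov, A. Lahdili and E. Legendre, \textit{From Kähler Ricci solitons to Calabi--Yau Kähler cones}, preprint, 2024.

\bibitem{Cal82} E. Calabi, \textit{Extremal Kähler metrics}, Seminar on Differential Geometry, Ann. of Math. Stud. \textbf{102}, Princeton Univ. Press, 1982, 259--290.

\bibitem{CLS} B. Chen, A.-M. Li and L. Sheng, \textit{Uniform K-stability for extremal metrics on toric varieties}, arXiv:1109.5228.

\bibitem{CC} X. Chen and J. Cheng, \textit{On the constant scalar curvature Kähler metrics (II): existence results}, J. Amer. Math. Soc. \textbf{34} (2021), 937--1009.

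\bibitem{Cox} D. Cox, J. Little and H. Schenck, \textit{Toric varieties}, Grad. Stud. Math. \textbf{124}, Amer. Math. Soc., 2011.

\bibitem{DJ} T. Delcroix and S. Jubert, \textit{An effective weighted K-stability condition for polytopes and semisimple principal toric fibrations}, arXiv:2202.02996.

\bibitem{Don} S. K. Donaldson, \textit{Scalar curvature and stability of toric varieties}, J. Differential Geom. \textbf{62} (2002), 289--349.

\bibitem{He} W. He, \textit{On Calabi's extremal metric and properness}, Trans. Amer. Math. Soc. \textbf{372} (2019), 5595--5619.

\bibitem{HSY} D. Hwang, H. Sato and N. Yotsutani, \textit{Toric Fano manifolds that do not admit extremal Kähler metrics}, arXiv:2411.17574.

\bibitem{Jub} S. Jubert, \textit{A Yau--Tian--Donaldson correspondence on a class of toric fibrations}, arXiv:2108.12297.

\bibitem{Leg} E. Legendre, \textit{Toric geometry of convex quadrilaterals}, J. Symplectic Geom. \textbf{9} (2011), 343--385.

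\bibitem{LT} E. Lerman and S. Tolman, \textit{Hamiltonian torus actions on symplectic orbifolds and toric varieties}, Trans. Amer. Math. Soc. \textbf{349} (1997), 4201--4230.

\bibitem{LSY} C. Li, L. Sheng and Y. Yao, \textit{K-unstable toric varieties and secondary polytopes}, arXiv:2610.05179.

\bibitem{LX} C. Li and C. Xu, \textit{Special test configuration and K-stability of Fano varieties}, Ann. of Math. \textbf{180} (2014), 197--232.

\bibitem{Liu} J. Liu, \textit{Disproof of the Yau--Tian--Donaldson conjecture}, preprint, 2026.

\bibitem{Nak} S. Nakamura, \textit{Soliton-type metrics associated with weighted constant scalar curvature Kähler metrics on Fano manifolds}, arXiv:2602.06306.

\bibitem{Roc} R. T. Rockafellar, \textit{Convex analysis}, Princeton Univ. Press, 1970.

\bibitem{Sze} G. Székelyhidi, \textit{Optimal test-configurations for toric varieties}, J. Differential Geom. \textbf{80} (2008), 501--523.

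\bibitem{WZhou} X.-J. Wang and B. Zhou, \textit{On the existence and nonexistence of extremal metrics on toric Kähler surfaces}, Adv. Math. \textbf{226} (2011), 4429--4455.

\bibitem{WZhu} X.-J. Wang and X. Zhu, \textit{Kähler--Ricci solitons on toric manifolds with positive first Chern class}, Adv. Math. \textbf{188} (2004), 87--103.

\bibitem{Yao} Y. Yao, \textit{Mabuchi solitons and relative Ding stability of toric Fano varieties}, Int. Math. Res. Not. (2022).

\bibitem{YZ} N. Yotsutani and B. Zhou, \textit{Relative algebro-geometric stabilities of toric manifolds}, Tohoku Math. J. \textbf{71} (2019), 495--524.

\bibitem{ZZ} B. Zhou and X. Zhu, \textit{Relative K-stability and modified K-energy on toric manifolds}, Adv. Math. \textbf{219} (2008), 1327--1362.

\end{thebibliography}

\end{document}
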